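\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\renewcommand{\S}{\mathbb S}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bn}{\mathbf n}
\newcommand{\z}{\mathbf z}
\newcommand{\Var}{\operatorname{Var}}

\title{Renormalization of Liouville Quantum Gravity\\ beyond the Seiberg bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The regularized correlation functions of Liouville theory on the sphere are finite exactly when $\sum_i\alpha_i>2Q$. David, Kupiainen, Rhodes and Vargas renormalized them under the further assumptions $\alpha_i\le Q$ and $\gamma<2$. We remove both assumptions: for all real weights with $\sum_i\alpha_i>2Q$ and all $\gamma\in(0,2]$ we find the exact renormalization, the limit, and the limiting law of the field and of its area measure. The weights freeze at an explicit level $\lambda\ge Q$, and the excess charge condenses into independent Gamma distributed atoms. We also prove the conjecture of the same authors that the semiclassical limit of the theory with $Q$-punctures is the hyperbolic metric with cusps.
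\end{abstract}

\noindent{\bf Key words or phrases:} Liouville Quantum Gravity, Gaussian multiplicative chaos, Seiberg bound, freezing, cusp singularity, semiclassical limit.

\tableofcontents

\section{Introduction and main results}

This paper describes what becomes of Liouville Quantum Gravity (LQG) when the weights of the vertex operators are not bounded by $Q$. We first recall the construction of \cite{DKRV} and the earlier work on this question, and then state the results. For background, see \cite{Sei} on the physics side and \cite{DKRV,BP} on the probabilistic side.

\subsection{Summary of LQG and of earlier work}

Fix $\gamma\in(0,2]$ and $\mu>0$, and put $Q=\frac2\gamma+\frac\gamma2$. Identify $\S^2$ with $\C\cup\{\infty\}$ and write $|z|_+=\max(|z|,1)$. Let $X$ be the Gaussian Free Field (GFF) with zero mean on the unit circle. The Liouville field is
$$\phi=c+X-2Q\ln|z|_+,\qquad c\in\R,$$
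and $M=e^{\gamma\phi}d^2z$ is its chaos measure (Section \ref{s:back}). The theory is given by
$$d\mu_L=e^{-2Qc}e^{-\mu M(\C)}\,d\P(X)\,dc .$$
Other background metrics give the same measure on $\phi$ up to a constant factor, and this measure is M\"obius invariant \cite{DKRV,BP}. Let $z_1,\dots,z_n$ be distinct points. After a dilation we may assume that they lie in the open unit disc. With $\phi_\epsilon$ the circle average, set
$$V_{\alpha,\epsilon}(z)=\epsilon^{\alpha^2/2}e^{\alpha\phi_\epsilon(z)},\qquad
\Pi_{\alpha,\z,\epsilon}(F)=\int F\prod_iV_{\alpha_i,\epsilon}(z_i)\,d\mu_L,\qquad \Pi_{\alpha,\z,\epsilon}=\Pi_{\alpha,\z,\epsilon}(1).$$
Integration in $c$ shows that $\Pi_{\alpha,\z,\epsilon}$ is finite if and only if
\begin{equation}\label{sigma}
\sigma:=\sum_i\alpha_i-2Q>0,
\end{equation}
and that it is then proportional to $\mu^{-\sigma/\gamma}$. Under the normalized measure $\P_{\alpha,\z,\epsilon}$, the total mass $M(\C)$ has the Gamma law of shape $\sigma/\gamma$ and rate $\mu$.

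For $\gamma<2$, the limit of $\Pi_{\alpha,\z,\epsilon}$ is positive exactly when the second Seiberg bound $\alpha_i<Q$ holds for all $i$ \cite{DKRV}. The main theorem of \cite{DKRV2} treats $\alpha_i\le Q$. If $k$ weights equal $Q$, and $\epsilon$-discs around these points are removed from the interaction, then $(-\ln\epsilon)^{k/2}\Pi_{\alpha,\z,\epsilon}$ has a positive limit. For three insertions, Baverez \cite{Bav} and Baverez and Wong \cite{BW} identified such limits with derivatives of the DOZZ formula.

The closest work beyond the bound is \cite{BW}, which studies the collision of one pair of insertions for $\gamma<2$. When the pair has total weight above $Q$, negative moments of the chaos decay like a power of the distance, with a logarithmic correction of exponent $\frac32$, $\frac12$ or $0$. This is the analogue of the case $(k,m)=(0,1)$ below.

\subsection{Main results}

Assume only \eqref{sigma}. Define the \emph{freezing level} and the frozen weights by
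$$\lambda=\min\Big\{t\ge Q:\ \sum_i\min(\alpha_i,t)\ge2Q\Big\},\qquad \hat\alpha_i=\min(\alpha_i,\lambda).$$
Put $u=\lambda-Q$, $b_i=\alpha_i-\hat\alpha_i$, $\hat\sigma=\sum_i\hat\alpha_i-2Q\ge0$, and
$$k=\#\{i:\alpha_i=\lambda\},\qquad m=\#\{i:\alpha_i>\lambda\},\qquad \zeta=\frac12\sum_{\alpha_i>\lambda}\big((\alpha_i-Q)^2-u^2\big).$$
There are three phases, according as $\sum_i\min(\alpha_i,Q)-2Q$ is positive, zero or negative. With $\Phi$ the standard normal distribution function, we attach to them an exponent $\vartheta$ and a function $w$:
$$\begin{array}{c|c|c|c}
\text{phase}&&\vartheta&w(\eta)\\\hline
\rm I&\lambda=Q,\ \hat\sigma>0&(k+3m)/2&\\
\rm II&\lambda=Q,\ \hat\sigma=0&m-1/2&\mathbf 1_{\eta>0}\,(2\eta\Phi'(\eta))^m(2\Phi(\eta)-1)^k\\
\rm III&\lambda>Q,\ \hat\sigma=0&(m-1)/2&\Phi'(\eta)^m\,\Phi(\eta)^k
\end{array}$$
In phases II and III we have $m\ge1$, because $\sigma>0$.

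For weights $\alpha_i\le Q$ satisfying \eqref{sigma}, Section \ref{s:dec} defines an explicit finite measure on fields, with total mass $\Pi^*_{\alpha,\z}>0$ and normalized version $\P^*_{\alpha,\z}$. If all $\alpha_i<Q$, it is the measure of \cite{DKRV}. The constants $\kappa_u(b)\in(0,\infty)$, defined in \eqref{K}, depend only on $\gamma,u,b$.

\begin{theorem}\label{t1}
For every $\gamma\in(0,2]$ and all real weights with $\sum_i\alpha_i>2Q$,
$$\lim_{\epsilon\to0}\ \epsilon^{-\zeta}(-\ln\epsilon)^{\vartheta}\,\Pi_{\alpha,\z,\epsilon}=\mathcal L\prod_{\alpha_i>\lambda}\kappa_u(b_i)\,\mu^{-b_i/\gamma}\in(0,\infty),$$
where
$$\mathcal L=\Big(\frac2\pi\Big)^{\frac{k+m}2}\Pi^*_{\hat\alpha,\z}\ \text{ in phase \rm I},\qquad
\mathcal L=\int_\R w(\eta)\,d\eta\ \prod_{i<j}|z_i-z_j|^{-\hat\alpha_i\hat\alpha_j}\ \text{ in phases \rm II, III}.$$
\end{theorem}

In phase I a weight above $Q$ thus acts as a $Q$-puncture, and in the other phases the limit is a free field correlation. The next theorem shows where the excess charge goes. Fields are taken in $H^{-1}(\S^2)$, and measures on $\S^2$ carry the weak topology.

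\begin{theorem}\label{t2}
Let $\mathcal A=\sum_{\alpha_i>\lambda}\Gamma_i\delta_{z_i}$, where the $\Gamma_i$ are independent Gamma variables of shape $b_i/\gamma$ and rate $\mu$. Under $\P_{\alpha,\z,\epsilon}$ the following convergences hold in law as $\epsilon\to0$. In phase {\rm I},
$$(\phi,M)\to(\phi^*,M^*+\mathcal A),$$
where $(\phi^*,M^*)$ has law $\P^*_{\hat\alpha,\z}$ and is independent of $\mathcal A$. In phases {\rm II} and {\rm III},
$$\Big(\phi-c,\ \frac{u\ln\epsilon-c}{\sqrt{-\ln\epsilon}},\ M\Big)\to\Big(X-\sum_i\hat\alpha_i\ln|\cdot-z_i|,\ \eta,\ \mathcal A\Big),$$
where the GFF $X$, $\eta$ and $\mathcal A$ are independent, and $\eta$ has density proportional to $w$.
\end{theorem}

The measure $\Pi^*$ is also the limit of the theories below the bound.

\begin{theorem}\label{t3}
Let $\gamma\in(0,2]$, $\sigma>0$ and $\alpha_i\le Q$ for all $i$. Let $\alpha_i'\uparrow Q$ if $\alpha_i=Q$, and $\alpha'_i=\alpha_i$ otherwise. Then
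$$\Pi^*_{\alpha',\z}\prod_{\alpha_i=Q}\frac1{2(Q-\alpha_i')}\to\Pi^*_{\alpha,\z},$$
and the law of $\phi$ under $\P^*_{\alpha',\z}$ converges weakly to its law under $\P^*_{\alpha,\z}$.
\end{theorem}

Finally we let $\gamma\to0$. Fix $\mu_0>0$ and $\chi_i\le2$ with $\sum_i\chi_i>4$. By \cite{Hei}, the equation $\Delta\varphi=2\pi\mu_0e^{\varphi}$ has a unique solution $\varphi_*$ on $\C\setminus\{z_1,\dots,z_n\}$ such that $\varphi_*=-4\ln|z|+O(1)$ at infinity and
\begin{equation}\label{cusp}
\varphi_*(z)=-\chi_i\ln|z-z_i|-2\cdot\mathbf 1_{\chi_i=2}\ln\ln\tfrac1{|z-z_i|}+O(1)\qquad(z\to z_i).
\end{equation}
The metric $e^{\varphi_*}|dz|^2$ has constant negative curvature, with a cusp wherever $\chi_i=2$.

\begin{theorem}\label{t4}
Take $\mu=\mu_0/\gamma^2$, $\alpha_i=Q$ if $\chi_i=2$, and $\alpha_i=\chi_i/\gamma$ otherwise. Under $\P^*_{\alpha,\z}$, the field $\gamma\phi$ converges to $\varphi_*$ in probability in $H^{-1}(\S^2)$ as $\gamma\to0$. Moreover, for $t>0$ and smooth $g$ vanishing near the $z_i$,
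\begin{equation}\label{ld}
\limsup_{\gamma\to0}\gamma^2\ln\P^*_{\alpha,\z}\big(|(\gamma\phi-\varphi_*,g)|>t\big)<0 .
\end{equation}
\end{theorem}

\noindent{\bf Remark 1.} {\it The main theorem of \cite{DKRV2} corresponds to $m=0$, $\gamma<2$. That paper expects its method to adapt to $\gamma=2$, but does not treat this case. We remove no discs from the interaction. If some of the discs $B(z_i,\epsilon)$ are removed, Theorems \ref{t1} and \ref{t2} still hold, with $M$ restricted accordingly. One replaces the factor $\Psi_Q$ by $1$ in \eqref{W} and \eqref{K} at these points, and the proofs are unchanged.}

\medskip
\noindent{\bf Remark 2.} {\it Theorem \ref{t3} answers \cite[Remark 3]{DKRV2} for any number of insertions. Special cases are contained in \cite{Bav,BW}, and Ang, Sun and Yu \cite{ASY} define boundary insertions of weight $Q$ by the same kind of limit.}

\medskip
\noindent{\bf Remark 3.} {\it Theorem \ref{t4} is the conjecture of \cite[Remark 4]{DKRV2}. Lacoin, Rhodes and Vargas \cite{LRV} proved the case where all $\chi_i<2$, and \cite{GKS} treats closed manifolds without insertions. Both papers also identify the Gaussian fluctuations. We do not do this in the presence of cusps.}

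\medskip
The radial decomposition and the barrier leading to a Bessel process are taken from \cite{DKRV2}, and related path decompositions appear in \cite{Bav,BW}. Our main tool is a set of asymptotics for Brownian bridges killed by the lateral chaos, valid in every $L^p$ of the environment. They let us multiply the contributions of different punctures, and they use only moments of the chaos of order below one, which is why $\gamma=2$ is covered.

\section{Background and notations}\label{s:back}

\noindent{\bf Basic notations.} $\|\cdot\|_p$ is the norm of $L^p(\P)$. The symbols $\bP,\bE$ refer to auxiliary paths independent of the field, $B$ is a standard Brownian motion, and $p_T$ is the density of $B_T$. Fields are paired with measures, or with functions through the round volume, by $(\cdot,\cdot)$.

\medskip
\noindent{\bf Free field and chaos.} The covariance of $X$ is $G(x,y)=\ln\frac{|x|_+|y|_+}{|x-y|}$. The chaos is $M=\lim_{\epsilon\to0}\epsilon^{\gamma^2/2}e^{\gamma\phi_\epsilon}d^2z$, with an extra factor $\sqrt{-\ln\epsilon}$ if $\gamma=2$. We use the following facts; see \cite{RV,BP} for $\gamma<2$ and \cite{DRSV,HRV,Pow} for $\gamma=2$.
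\begin{itemize}
\item[(C1)] $M$ is a local function of the field. Adding a continuous function $v$ to the field multiplies $M$ by $e^{\gamma v}$. The chaos of $\phi(a\cdot+b)+Q\ln|a|$ is the pullback of $M$.
\item[(C2)] For fixed $c$, $M$ is a.s. finite and does not charge a given circle. The mass of a bounded nonempty open set has finite moments of all orders $p\in(-\infty,1)$.
\end{itemize}

\noindent{\bf Path measures.} For $u>0$ let $\bn_x^u$ be the law of $\omega_s=x+B_s-us$. For $N>x$ let $\bn_x^{0,N}$ be $N-x$ times the law of $N-R$, where $R$ is a $3d$ Bessel process started at $N-x$. Up to time $L$, this measure has density $(N-\omega_L)\mathbf 1\{\max_{[0,L]}\omega<N\}$ with respect to Brownian motion started at $x$. It therefore increases with $N$ to a measure $\bn_x^0$, which is covariant under translations of $x$ and satisfies
\begin{equation}\label{markov}
\bn^0_x\big[F(\omega|_{[0,L]})F'(\omega_{L+\cdot})\big]=\bE_x\big[F(\omega|_{[0,L]})\,\bn^0_{\omega_L}[F']\big].
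\end{equation}
By Williams' decomposition \cite{RY}, the maximum under $\bn_x^0$ is distributed as Lebesgue measure on $(x,\infty)$. After reaching it, the path equals its maximum minus an independent Bessel process started at $0$.

\medskip
\noindent{\bf Killed paths.} Call a stationary random measure $\nu$ on $\R$ \emph{admissible} if $\E[\nu([0,1])^p]<\infty$ for all $p\in(-\infty,\frac12]$. Then $\nu_T=\nu(T+\cdot)$ and $\nu^T=\nu(T-\cdot)$ are admissible, and their laws do not depend on $T$. Put $I_J=\int_Je^{\gamma\omega_s}\nu(ds)$ and
$$\Psi_u(x;\nu)=\bn^u_x\big[e^{-I_{[0,\infty)}}\big]\quad(u\ge0),\qquad \beta_T(x,y;\nu)=\bE_T^{x,y}\big[e^{-I_{[0,T]}}\big],$$
where $\bE_T^{x,y}$ refers to the Brownian bridge from $x$ to $y$ of length $T$.

Almost surely $\nu([j,j+1])\le j^3$ and $R_s\ge s^{1/3}$ for large $j$ and $s$. So $I_{[0,\infty)}$ is finite $\bn^u_x$-a.e., and $\Psi_u>0$. Since
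$$\Psi_u(x;\nu)=\bn_0^u\big[\exp(-e^{\gamma x}I_{[0,\infty)})\big],$$
the function $\Psi_u$ is nonincreasing in $x$, and continuous if it is finite. For $u>0$ it tends to $1$ as $x\to-\infty$.

\section{Decomposition of the correlation functions}\label{s:dec}

\subsection{Reduction to a single puncture}

Fix $r$ so small that the closed discs $\D_i$ of centre $z_i$ and radius $r$ are disjoint and lie in the open unit disc. Let $D$ be the complement of their union. Define the radial and lateral parts
$$\omega^i_s=\phi_{re^{-s}}(z_i)+Q\ln(re^{-s})=x_i+B^i_s-Qs\quad(s\ge0),$$
$$Y^i(s,\theta)=X(z_i+re^{-s+\sqrt{-1}\theta})-X_{re^{-s}}(z_i)\quad(s\in\R).$$
Here $x_i=c+\xi_i$ with $\xi_i=X_r(z_i)+Q\ln r$. Computing covariances shows that each $Y^i$ is stationary in $s$, and that the $B^i$ are independent Brownian motions. They are also independent of the field on $D$, of the $\xi_j$, and of the $Y^j$ restricted to $s\ge0$.

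By (C1), the image of the chaos of $X$ under $z\mapsto s=\ln(r/|z-z_i|)$ has the form
$$e^{\gamma(X_{re^{-s}}(z_i)+Q\ln(re^{-s}))}\,\nu_i(ds),$$
where $\nu_i$ is a function of $Y^i$ that commutes with translations in $s$. In particular $M(\D_i)=\int_0^\infty e^{\gamma\omega^i_s}\nu_i(ds)$. By (C2) and H\"older's inequality $\nu_i$ is admissible. Its law depends only on $\gamma$.

From now on we allow $\mu$ to be a positive continuous function on $\S^2$, equal to a constant $\mu_i$ on $\D_i$. Let $F$ be a bounded function of the field on $D$, and write $\epsilon=re^{-T}$. With $\Delta_\alpha=\frac\alpha2(Q-\frac\alpha2)$ we have $V_{\alpha_i,\epsilon}(z_i)=\epsilon^{-2\Delta_{\alpha_i}}e^{\alpha_i\omega^i_T}$. Hence
$$V_{\alpha_i,\epsilon}(z_i)=\epsilon^{2\Delta_{\hat\alpha_i}-2\Delta_{\alpha_i}}\cdot r^{\hat\alpha_i^2/2}e^{\hat\alpha_i(c+X_r(z_i))}\cdot e^{\hat\alpha_iB^i_T-\hat\alpha_i^2T/2}\cdot e^{b_i\omega_T^i},$$
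and the powers of $\epsilon$ add up to $\zeta$. Put $\mathcal V_\alpha=\prod_ir^{\alpha_i^2/2}e^{\alpha_iX_r(z_i)}$. Integrating out the $B^i$ with Girsanov's theorem gives
\begin{equation}\label{main}
\Pi_{\alpha,\z,\epsilon}(F)=\epsilon^\zeta\int_\R e^{\hat\sigma c}\,\E\Big[F\,\mathcal V_{\hat\alpha}\,e^{-\int_D\mu\,dM}\prod_iW_T^{\alpha_i-Q}(x_i;\mu_i\nu_i)\Big]dc .
\end{equation}
Here, with $\hat a=\min(a,u)$, $b=a-\hat a$ and $\omega_s=x+B_s+\hat as$,
\begin{align}
W^a_T(x;\nu)&=\bE\big[e^{b\omega_T}e^{-I_{[0,T]}}\Psi_Q(\omega_T;\nu_T)\big]\nonumber\\
&=\int_\R p_T(y-x-\hat aT)\,e^{by}\,\beta_T(x,y;\nu)\,\Psi_Q(y;\nu_T)\,dy.\label{W}
\end{align}
The first line shows that $e^{-bx}W_T^a(x;\nu)$ is nonincreasing in $x$.

For weights $\alpha_i\le Q$ with $\sigma>0$ we now define $\Pi^*_{\alpha,\z}(\cdot)$. Start from the measure $e^{\sigma c}\mathcal V_\alpha\,d\P\,dc$, replace each $\omega^i$ by a path drawn from $\bn_{x_i}^{Q-\alpha_i}$, and weight the resulting field by $e^{-\int\mu\,dM}$. By Girsanov's theorem and \eqref{markov}, the result does not depend on $r$. For $F$ as above,
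\begin{equation}\label{star}
\Pi^*_{\alpha,\z}(F)=\int_\R e^{\sigma c}\,\E\Big[F\,\mathcal V_{\alpha}\,e^{-\int_D\mu\,dM}\prod_i\Psi_{Q-\alpha_i}(x_i;\mu_i\nu_i)\Big]dc .
\end{equation}

Theorems \ref{t1}--\ref{t3} follow from two propositions, proved in Sections \ref{s:Q} and \ref{s:ren}. In both, $\nu$ is admissible and $p\ge1$ is arbitrary.

\begin{proposition}\label{p1}
For every $q>0$ there is $C$ such that, for all $x\in\R$ and $u>0$,
$$\|\Psi_0(x;\nu)\|_p\le C(1+|x|)e^{-qx_+},\qquad\|\Psi_u(x;\nu)\|_p\le Cue^{Cu}(1+|x|)e^{-qx_+}.$$
Moreover $\Psi_u(x;\nu)/2u\to\Psi_0(x;\nu)$ in $L^p$ as $u\downarrow0$.
\end{proposition}

For $b>0$ we may therefore define
\begin{equation}\label{K}
K_T(\nu)=\int_\R e^{by}\,\Psi_u(y;\nu^T)\,\Psi_Q(y;\nu_T)\,dy,\qquad\kappa_u(b)=\E[K_0(\nu_1)].
\end{equation}
The process $K_T$ is stationary, positive and in every $L^p$. A shift of $y$ gives $K_T(\mu\nu)=\mu^{-b/\gamma}K_T(\nu)$ for constant $\mu$.

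\begin{proposition}\label{p2}
The following limits hold in $L^p$ as $T\to\infty$.

{\rm(i)} Let $u=0$ and fix $x$. Then
$$\begin{array}{ll}
W^a_T(x)\to\Psi_{-a}(x)&\text{if }a<0,\\[2pt]
T^{1/2}W^a_T(x)\to\sqrt{2/\pi}\,\Psi_0(x)&\text{if }a=0,\\[2pt]
T^{3/2}W^a_T(x)-\sqrt{2/\pi}\,\Psi_0(x)K_T\to0&\text{if }a>0.
\end{array}$$
For each $\delta>0$, the $L^p$ norms of $W^a_T(x)$, $T^{1/2}W^a_T(x)$ and $T^{3/2}W^a_T(x)$ respectively are at most $Ce^{\delta|x|}$, for all $x$ and all $T\ge T_0(\delta)$.

{\rm(ii)} Let $x=x_0-uT-\eta\sqrt T$ with $x_0,\eta$ fixed, and $\eta>0$ if $u=0$. Then
$$\begin{array}{c|c|c}
&u=0&u>0\\\hline
a<u&W_T^a(x)\to1&W_T^a(x)\to1\\
a=u&W_T^a(x)\to2\Phi(\eta)-1&W_T^a(x)\to\Phi(\eta)\\
a>u&TW_T^a(x)-2\eta\Phi'(\eta)K_T\to0&T^{1/2}W_T^a(x)-\Phi'(\eta)K_T\to0
\end{array}$$
If $a\le u$, then $W_T^a\le1$. If $a>u$, the $L^p$ norm of $TW_T^a(x)$ (for $u=0$), or of $T^{1/2}W_T^a(x)$ (for $u>0$), is at most $Ce^{|x_0|-|\eta|/2}$, for all real $x_0,\eta$ and all $T\ge T_0$.
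\end{proposition}

The variables $\xi_i$ are correlated with the lateral fields. By monotonicity and Lemma \ref{a1}, the limits and bounds of both propositions remain valid when the argument is shifted by $\xi_i$.

\subsection{Proof of Theorem \ref{t1}}

\emph{Phase I.} By (C2), $\|e^{-\int_D\mu\,dM}\|_p\le Ce^{-qc_+}$ for all $p,q$. Take $n\delta<\hat\sigma$ in Proposition \ref{p2}(i). By H\"older's inequality, $T^\vartheta$ times the integrand of \eqref{main} is dominated by an integrable function of $c$. Proposition \ref{p1} shows in the same way that \eqref{star} is finite, and it is positive for $F=1$.

For fixed $c$, H\"older's inequality lets us replace each $W_T$ by its asymptotic form. By Lemma \ref{a2}, each factor $K_T(\mu_i\nu_i)$ can then be replaced by its mean. This gives
\begin{equation}\label{limI}
\epsilon^{-\zeta}T^\vartheta\,\Pi_{\alpha,\z,\epsilon}(F)\to\Big(\frac2\pi\Big)^{\frac{k+m}2}\Pi^*_{\hat\alpha,\z}(F)\prod_{\alpha_i>Q}\kappa_0(b_i)\mu_i^{-b_i/\gamma}.
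\end{equation}

\emph{Phases II and III.} Here $\hat\sigma=0$. Substitute $c=-uT-\eta\sqrt T$, which produces a factor $\sqrt T$. Take $F=F_1(X|_D)F_2(\eta)$ with $F_1,F_2$ bounded. Since $m\ge1$, Proposition \ref{p2}(ii) dominates the rescaled integrand by $Ce^{-|\eta|/2}$. The factor $e^{-\int_D\mu\,dM}$ tends to $\mathbf 1_{\eta>0}$ in phase II and to $1$ in phase III. Using Lemma \ref{a2} again,
\begin{equation}\label{limII}
\epsilon^{-\zeta}T^\vartheta\,\Pi_{\alpha,\z,\epsilon}(F)\to\E[F_1\mathcal V_{\hat\alpha}]\int_\R F_2(\eta)w(\eta)\,d\eta\prod_{\alpha_i>\lambda}\kappa_u(b_i)\mu_i^{-b_i/\gamma}.
\end{equation}
Finally $\E[\mathcal V_{\hat\alpha}]=\prod_{i<j}|z_i-z_j|^{-\hat\alpha_i\hat\alpha_j}$ and $T\sim-\ln\epsilon$.\qed

\subsection{Proof of Theorems \ref{t2} and \ref{t3}}

We first prove tightness, with $\mu$ constant. Let $g$ be smooth and let $v=\E[X(\cdot)(X,g)]$. By Girsanov's theorem, inserting $e^{(X,g)}$ shifts $X$ by $v$. This replaces $\mu$ by $\mu e^{\gamma v}\ge\mu e^{-\gamma\|v\|_\infty}$. Since $\Pi_{\alpha,\z,\epsilon}$ is proportional to $\mu^{-\sigma/\gamma}$, we get
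\begin{equation}\label{tight}
\E_{\alpha,\z,\epsilon}\big[e^{(X,g)}\big]\le\exp\Big(\tfrac12\Var(X,g)+\big(\sigma+\textstyle\sum_i|\alpha_i|\big)\|v\|_\infty\Big).
\end{equation}
Take $g=\pm\ell e$, where $e$ is a normalized spherical harmonic of degree $\ell\ge1$. As $\|e\|_\infty\le C\sqrt\ell$, both $\|v\|_\infty$ and $\Var(X,g)$ are bounded by an absolute constant. Thus $\E_{\alpha,\z,\epsilon}[(X,e)^2]\le C\ell^{-2}$. So the field modulo constants is bounded in mean square in $H^{-1/2}$, and hence tight in $H^{-1}$.

The constant is controlled by one test function supported in $D$, using \eqref{limI} for $\phi$ in phase I and \eqref{limII} for $\phi-c$ otherwise. The measure $M$ is tight because the law of its total mass does not depend on $\epsilon$.

Smooth functions vanishing near the $z_i$ are dense in $H^1(\S^2)$, and $r$ is arbitrarily small. It is therefore enough to find the limit of $\E_{\alpha,\z,\epsilon}[Fe^{-\int f\,dM}]$, for $F$ as in \eqref{limI} or \eqref{limII} and for continuous $f\ge0$ that is constant on each $\D_i$. Apply these formulas with $\mu+f$ and with $\mu$, and take the ratio. This produces the factor
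$$\prod_{\alpha_i>\lambda}\big(1+f(z_i)/\mu\big)^{-b_i/\gamma}=\E\big[e^{-\int f\,d\mathcal A}\big].$$
In phase I the remaining factor is $\E^*_{\hat\alpha,\z}[Fe^{-\int f\,dM}]$. In phases II and III, the weight $\mathcal V_{\hat\alpha}$ shifts $X$ on $D$ by
$$\sum_i\hat\alpha_iG(\cdot,z_i)=2Q\ln|\cdot|_+-\sum_i\hat\alpha_i\ln|\cdot-z_i|.$$
Theorem \ref{t2} follows.

For Theorem \ref{t3}, apply Proposition \ref{p1} and Lemma \ref{a1} in \eqref{star}, with the same domination as in phase I. For $g$ of mean zero, \eqref{tight} passes to $\P^*_{\alpha',\z}$ by weak convergence. It gives tightness uniformly in $\alpha'$, and the limit is identified as before.\qed

\section{Construction of the $Q$-vertex}\label{s:Q}

In this section we estimate $\beta_T$ and prove Proposition \ref{p1}. Write $\bar\omega=\max_{[0,T]}\omega$, and recall that
\begin{equation}\label{max}
\bP_T^{x,y}(\bar\omega\le l)=1-e^{-2(l-x)(l-y)/T}\qquad(l\ge\max(x,y)).
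\end{equation}

\begin{lemma}\label{l1}
For $p\ge1$ and $q>0$ there is $C$ such that, for all $T\ge8$, $N\ge0$ and $x,y\in\R$,
\begin{align}
\big\|\bE_T^{x,y}[e^{-I_{[0,T]}};\bar\omega>N]\big\|_p&\le C\,\frac{1+|x|+|y|}T\,e^{C(|x|+|y|)/T}e^{-q\max(N,x,y)},\label{b1}\\
\|\beta_T(x,y)\|_p&\le C\,\frac{(1+|x|)(1+|y|)}T\,e^{C(|x|+|y|)/T}e^{-q\max(0,x,y)}.\label{b2}
\end{align}
\end{lemma}

\begin{proof}
The time of the maximum cuts $[0,T]$ in two. Let $J$ be the unit interval adjacent to this time in the longer part. We have $e^{-t}\le Ct^{-4q/\gamma}$, and $\nu$ is stationary with all negative moments. Hence, for each fixed path,
$$\|e^{-I_{[0,T]}}\|_p\le Ce^{-4q\min_J\omega}.$$

Condition on $\bar\omega=l$ and on the time of the maximum. Read from that time, $l-\omega$ is on each side a $3d$ Bessel bridge from $0$ to $l-x$ or $l-y$ \cite{PY2}. Such a bridge is the norm of the sum of a centred $3d$ Brownian bridge and a linear function. On the longer side, the slope of this function is at most $2(2l-x-y)/T$. So the conditional mean of $e^{4q(l-\min_J\omega)}$ is at most $Ce^{8q(2l-x-y)/T}$.

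By \eqref{max}, the density of $\bar\omega$ is at most $2(2l-x-y)/T$. By Minkowski's inequality and $T\ge8$, the left side of \eqref{b1} is thus at most
$$C\,e^{8q(|x|+|y|)/T}\int_{\max(N,x,y)}^\infty\frac{2l+|x|+|y|}T\,e^{-2ql}\,dl .$$
This proves \eqref{b1}. For \eqref{b2}, take $N=0$ and add $\bP_T^{x,y}(\bar\omega\le0)\le2x_-y_-/T$.
\end{proof}

\begin{lemma}\label{l2}
Fix $x$ and let $T\to\infty$, with $y$ allowed to depend on $T$. In every $L^p$:
\begin{itemize}
\item[\rm(a)] if $y/T\to-u<0$, then $\beta_T(x,y;\nu)\to\Psi_u(x;\nu)$;
\item[\rm(b)] if $y\to-\infty$ and $y/T\to0$, then $\frac T{2|y|}\beta_T(x,y;\nu)\to\Psi_0(x;\nu)$;
\item[\rm(c)] if $y$ is fixed, then $\frac T2\beta_T(x,y;\nu)-\Psi_0(x;\nu)\Psi_0(y;\nu^T)\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), realize the bridge as $x+B_s+\frac sT(y-x-B_T)$. The slope tends to $-u$ almost surely, and dominated convergence applies.

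For (b) and (c), put $\theta=T/(2|y|)$ and $\theta=T/2$ respectively. Fix $N>\max(0,x,y)$ and $L\ge3$.

\emph{Step 1: high paths.} By \eqref{b1}, the event $\{\bar\omega>N\}$ contributes at most $Ce^{-N}$ to $\theta\beta_T$ in $L^p$, uniformly for large $T$.

\emph{Step 2: the middle of the bridge.} By \eqref{max}, $\theta\,\bP_T^{x,y}(\bar\omega\le N)\le C_N$. Given $\bar\omega\le N$, the process $N-\omega$ is a $3d$ Bessel bridge. By \cite{PY1} it stochastically dominates the Bessel bridge from $0$ to $0$, which is the norm of a centred $3d$ Brownian bridge $\mathbf b$.

Let $J=[j,j+1]$ with $2\le j\le T/2$. For $s\in[0,1]$ we have $\mathbf b_{j+s}=(1-\frac s{T-j})\mathbf b_j+\tilde{\mathbf b}_s$, where $\tilde{\mathbf b}$ is an independent centred bridge. The density of $\mathbf b_j$ is at most $Cj^{-3/2}$. Hence $\bE[e^{-\frac\gamma2\min_J|\mathbf b|}]\le Cj^{-3/2}$, and the same holds symmetrically near $T$. Cover $[L,T-L]$ by such intervals and use subadditivity of the square root:
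$$\E\,\bE_T^{x,y}\big[1\wedge I_{[L,T-L]}\,\big|\,\bar\omega\le N\big]\le C_N\,\E[\nu([0,1])^{1/2}]\sum_{j\ge L-1}j^{-3/2}\le C_NL^{-1/2}.$$
So deleting $I_{[L,T-L]}$ on $\{\bar\omega\le N\}$ changes $\theta\beta_T$ by a variable that is bounded by $C_N$ and has mean at most $C_NL^{-1/2}$. This tends to $0$ in $L^p$ as $L\to\infty$, uniformly for large $T$.

\emph{Step 3: the two ends.} Let $\omega=x+B$ and $\omega'=y+B'$ be independent Brownian motions. By the Markov property and \eqref{max}, what remains of $\theta\beta_T$ is
$$\bE\Big[e^{-\int_0^Le^{\gamma\omega}d\nu}\,e^{-\int_0^Le^{\gamma\omega'}d\nu^T}\,\mathbf 1\{\omega,\omega'\le N\text{ on }[0,L]\}\ \Theta_T\Big],$$
$$\Theta_T=\theta\,\frac{p_{T-2L}(\omega_L-\omega'_L)}{p_T(x-y)}\Big(1-e^{-2(N-\omega_L)(N-\omega'_L)/(T-2L)}\Big).$$
Since $x-y=o(T)$, the ratio of heat kernels tends to $1$. On the event in the indicator, $\Theta_T\le Ce^{C(|B_L|+|B'_L|)}$. Also $\Theta_T$ tends to $N-\omega_L$ in case (b), and to $(N-\omega_L)(N-\omega_L')$ in case (c). In case (b), the second exponential and the indicator for $\omega'$ tend to $1$ in probability, since the law of $\nu^T$ is fixed.

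Put $\Psi^{N,L}(x;\nu)=\bn_x^{0,N}[e^{-I_{[0,L]}}]\le N-x$. Up to an error tending to $0$ in $L^p$, the remaining term is therefore $\Psi^{N,L}(x;\nu)$ in case (b), and $\Psi^{N,L}(x;\nu)\Psi^{N,L}(y;\nu^T)$ in case (c).

\emph{Step 4: removal of the cutoffs.} As $L\to\infty$, $\Psi^{N,L}$ decreases to $\Psi^N=\bn_x^{0,N}[e^{-I_{[0,\infty)}}]$. In case (b) we have shown that
$$\limsup_{T\to\infty}\|\theta\beta_T-\Psi^N(x;\nu)\|_p\le Ce^{-N}.$$
So $\Psi^N(x;\nu)$ is Cauchy in $L^p$, and converges there to its increasing limit $\Psi_0(x;\nu)$. This proves (b). The convergence holds for every admissible measure, and for $\nu^T$ it is uniform in $T$. With H\"older's inequality, (c) follows.
\end{proof}

\noindent{\it Proof of Proposition \ref{p1}.} The bounds follow from \eqref{b2} and Lemma \ref{l2}(a),(b). Let $u_j\downarrow0$. By (a), choose $T_j\ge j/u_j$ so large that $\|\beta_{T_j}(x,-u_jT_j)-\Psi_{u_j}(x)\|_p\le u_j^2$. By (b), $\beta_{T_j}(x,-u_jT_j)/2u_j\to\Psi_0(x)$.\qed

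\section{Renormalization of a single vertex operator}\label{s:ren}

We now prove Proposition \ref{p2}. We use that $p_T(v)\le CT^{-1/2}e^{-|v|/\sqrt T}$, and that $\Psi_Q(y;\nu_T)\to1$ in $L^p$ as $y\to-\infty$, uniformly in $T$. By Minkowski's inequality, dominated convergence in \eqref{W} can be applied to $L^p$ norms.

\subsection{Proof of (i)}

For $a<0$, use the first line of \eqref{W}. We have $I_{[0,T]}\uparrow I_{[0,\infty)}$ and $\omega_T\to-\infty$, so $W_T^a\to\Psi_{-a}$. Also $W_T^a\le1$.

For $a=0$, substitute $y=-t\sqrt T$:
$$\sqrt T\,W^0_T(x)=\int_\R\Phi'(t+x/\sqrt T)\,\sqrt T\beta_T(x,-t\sqrt T)\,\Psi_Q(-t\sqrt T;\nu_T)\,dt .$$
By \eqref{b2}, the integrand has norm at most $Ce^{\delta|x|-|t|/2}$ for large $T$, and tends to $0$ if $t<0$. If $t>0$, it tends to $2t\Phi'(t)\Psi_0(x)$ by Lemma \ref{l2}(b). Finally $\int_0^\infty2t\Phi'(t)\,dt=\sqrt{2/\pi}$.

For $a>0$ we have $\hat a=0$ and $b=a$. By \eqref{b2} with $q>b+2$, the integrand of \eqref{W} times $T^{3/2}$ has norm at most $Ce^{\delta|x|-\min(b,1)|y|/2}$ for large $T$. Since $\sqrt Tp_T(y-x)\to(2\pi)^{-1/2}$, Lemma \ref{l2}(c) gives the limit.

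\subsection{Proof of (ii)}

Let $a>u$, so that $\hat a=u$. By \eqref{b2} with $q>b+2$, for large $T$ the integrand of \eqref{W} has norm at most
$$C\,T^{-1/2}e^{-|\eta|+|x_0|/\sqrt T}\ \frac{1+|x|}T\,e^{C|x|/T}\ e^{-\min(b,1)|y|/2}.$$
Here $(1+|x|)/T$ is at most $C(1+|x_0|+|\eta|)$ if $u>0$, and at most $T^{-1/2}$ times this if $u=0$. The stated bounds follow.

For the limits, note that $\sqrt Tp_T(y-x-uT)\to\Phi'(\eta)$ and that $\beta_T(x,y;\nu)=\beta_T(y,x;\nu^T)$. The law of $\nu^T$ does not depend on $T$, so Lemma \ref{l2} applies to the reversed bridge. If $u>0$, part (a) gives $\beta_T-\Psi_u(y;\nu^T)\to0$. If $u=0$, part (b) gives $\sqrt T\beta_T-2\eta\Psi_0(y;\nu^T)\to0$. Integrating in $y$ produces $K_T$.

Let $a\le u$, so that $b=0$, $W^a_T\le1$ and $\omega_s=x+B_s+as$. Then $\bar\omega/\sqrt T$ has a limit in law:
\begin{itemize}
\item if $a<u$, it is a constant in $[-\infty,0)$;
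\item if $a=u=0$, it is $\max_{[0,1]}B-\eta$;
\item if $a=u>0$, it is $B_1-\eta$.
\end{itemize}
In particular $\bP(|\bar\omega|\le T^{1/4})\to0$.

On $\{\bar\omega<-T^{1/4}\}$ we have $I_{[0,T]}\le e^{-\gamma T^{1/4}}\nu([0,T])\to0$ and $\Psi_Q(\omega_T;\nu_T)\to1$ in probability. Next consider $\{\bar\omega>T^{1/4}\}$. With probability tending to one, $\omega$ oscillates by at most $\ln T$ on every unit interval in $[0,T]$. Then $I_{[0,T]}\ge e^{\gamma T^{1/4}/2}\nu(J)$ for a unit interval $J$ depending only on $\omega$, so $I_{[0,T]}\to\infty$ in probability.

Hence $W_T^a(x)-\bP(\bar\omega<0)\to0$, which gives the first two rows of the table.\qed

\section{The semiclassical limit}

In this section $\gamma\le1$, and $\nu$ denotes any of the measures $\nu_i$. Its mean is $\E[\nu(ds)]=2\pi\,ds$. By Kahane's convexity inequality, each negative moment of $\nu([0,1])$ is bounded uniformly in $\gamma\le1$.

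\subsection{Estimates at the punctures}

\begin{lemma}\label{l3}
The constants below do not depend on $\gamma\le1$.

{\rm(a)} There is a variable $\Xi$ with $\|\Xi\|_p\le C_p/\gamma$ for all $p$, such that $\Psi_0(x;\nu)\le(2+|x|)^3\,\Xi$ for all $x$.

{\rm(b)} Let $u=0$, or $u=Q-\chi/\gamma$ with $\chi<2$ fixed. For $\delta\in(0,1)$ there is a variable $\Xi_\delta\ge0$ with $\E[\Xi_\delta]\le C_\delta$, such that for all $x\in\R$ and $t>0$,
$$-\ln\Psi_u(x;t\nu)\le2\delta\gamma^{-2}+te^{\gamma x}\,\Xi_\delta .$$
\end{lemma}

\begin{proof}
(a) Use Williams' decomposition. When the maximum $l$ is positive, bound $e^{-I}$ by $1/I_J$, where $J$ is the unit interval following the maximum. By Minkowski's inequality,
$$\|\Psi_0(x;\nu)\|_p\le|x|+\int_0^\infty e^{-\gamma l}\,\bE\big[e^{\gamma\max_{[0,1]}R}\big]\,\|\nu([0,1])^{-1}\|_p\,dl\le|x|+C_p/\gamma .$$
Since $\Psi_0$ is monotone, we can take $\Xi=\sum_{j\in\mathbb Z}(1+|j|)^{-3}\Psi_0(j;\nu)$.

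(b) If $u=Q-\chi/\gamma$, then $\bE[e^{\gamma(B_s-us)}]=e^{-(2-\chi)s}$. Jensen's inequality gives the claim with $\Xi_\delta=\int_0^\infty e^{-(2-\chi)s}\nu(ds)$.

Let $u=0$. Jensen's inequality for the probability measure $\bn_y^{0,y+1}\le\bn^0_y$ gives
$$-\ln\Psi_0(y;t\nu)\le te^{\gamma(y+1)}\int_0^\infty h(s)\,\nu(ds),\qquad h(s)=\bE\big[e^{-\gamma R_s}\,\big|\,R_0=1\big].$$
The Green function of $\R^3$ gives $\int_0^\infty h\le2\gamma^{-2}$.

Now apply \eqref{markov} with $L=\gamma^{-2}$, and shift the path on $[0,L]$ by $-\frac2\gamma\ln(1+\delta s)$. The shifted law has relative entropy at most $2\delta\gamma^{-2}$. Jensen's inequality under this law, together with $\bE[e^{\gamma B_s}]\le e^{1/2}$ for $s\le L$, proves the claim with
$$\Xi_\delta=e^{1/2}\int_0^L\frac{\nu(ds)}{(1+\delta s)^2}+\frac{e^{3/2}}{(1+\delta L)^2}\int_0^\infty h(s)\,\nu_L(ds).$$
Its mean is at most $C\delta^{-2}$.
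\end{proof}

\subsection{Proof of Theorem \ref{t4}}

We use \eqref{star}, letting first $\gamma\to0$ and then $r\to0$. Put $\rho=\mu_0e^{\varphi_*}d^2z$. By \eqref{cusp},
$$\Delta\varphi_*=2\pi\rho-2\pi\sum_i\chi_i\delta_{z_i},\qquad A_0:=\rho(\C)=\sum_i\chi_i-4,\qquad\iint|G|\,d\rho\,d\rho<\infty .$$
Also $\ell_i(r):=(\varphi_*)_r(z_i)+2\ln r\to-\infty$ as $r\to0$, and the oscillation of $\varphi_*$ on $\partial\D_i$ is bounded uniformly in $r$.

\emph{Step 1: shift by the classical solution.} Let $v$ equal $\varphi_*+4\ln|z|_+$ on $D$, extended harmonically into each $\D_i$. Let $\varsigma_i$ and $\varsigma_0$ be the uniform probability measures on $\partial\D_i$ and on the unit circle. Let $\varrho_i$ be the balayage of $\rho|_{\D_i}$ onto $\partial\D_i$. Then $v$ has finite Dirichlet energy, and
$$\tfrac1{2\pi}\Delta v=\rho|_D+\sum_i\varrho_i-\sum_i\chi_i\varsigma_i+4\varsigma_0 .$$

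Apply the Cameron--Martin theorem to replace $c+X$ by $c+X+v/\gamma$. Write $\psi=c+X$ for the new variable. Up to a constant, the linear terms in the exponent of \eqref{star} combine into
$$\gamma^{-1}(\psi,\rho|_D+\tau),\qquad\tau=\sum_i\varrho_i+\gamma^2\Big(\tfrac12\sum_{\chi_i=2}\varsigma_i-\varsigma_0\Big).$$
The measure $\rho|_D+\tau$ has total mass $\gamma\sigma$, which tends to $A_0$. On $D$ we now have
$$\gamma\phi=\varphi_*+\gamma\psi-\gamma^2\ln|z|_+,\qquad\mu M=\gamma^{-2}e^{\gamma c}:\!e^{\gamma X}\!:\rho,$$
where $:\!e^{\gamma X}\!:$ is the chaos normalized to have mean one. Each $\nu_i$ is replaced on $[0,\infty)$ by a measure $\nu_i'$ with $C^{-1}\nu_i\le\nu_i'\le C\nu_i$, where $C$ does not depend on $r$ or $\gamma$.

Put $A=\rho(D)$, $\bar\rho=\rho|_D/A$, and
$$\tilde X=X-(X,\bar\rho),\qquad f=\ln\int:\!e^{\gamma X}\!:d\bar\rho-\gamma(X,\bar\rho).$$
Change variables from $c$ to $U=\gamma c+\ln\int:\!e^{\gamma X}\!:d\bar\rho$, so that $\gamma\psi=U-f+\gamma\tilde X$. We obtain $\E^*_{\alpha,\z}[F]=Z(F)/Z(1)$, where
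\begin{equation}\label{Z}
Z(F)=\int_\R e^{\gamma^{-2}(\gamma\sigma U-A(e^U-1))}\,\E\Big[F\,e^{-\sigma f/\gamma}\,e^{(\tilde X,\tau)/\gamma}\prod_iH_i\Big]dU,
\end{equation}
$$H_i=\Psi_{Q-\alpha_i}(x_i;\mu\nu_i'),\qquad\gamma x_i=U-f+\gamma\tilde X_r(z_i)+\ell_i(r)+\tfrac{\gamma^2}2\ln r .$$

Since $\rho$ has finite energy, $\Var(X,\bar\rho)$ is bounded uniformly in $r$. Balayage decreases energy, so $\Var(X,\varrho_i)\le\iint_{\D_i\times\D_i}G\,d\rho\,d\rho\to0$ as $r\to0$. The mass of $\varrho_i$ also tends to $0$. Therefore
\begin{equation}\label{var}
\lim_{r\to0}\lim_{\gamma\to0}\Var(\tilde X,\tau)=0,\qquad\lim_{r\to0}A=A_0 .
\end{equation}

\emph{Step 2: the denominator.} Restrict \eqref{Z} to $|U|\le\gamma$ and to the event on which, for all $i$,
$$|f|\le\gamma,\qquad|(\tilde X,\tau)|\le\gamma^{-1/2},\qquad|\tilde X_r(z_i)|\le\gamma^{-1/2},\qquad\Xi^i_\delta\le4nC_\delta .$$
Here $\Xi^i_\delta$ is the variable of Lemma \ref{l3}(b) for $\nu_i$. By Lemma \ref{a3} and Markov's inequality, this event has probability at least $\frac12$ for small $\gamma$. On it $\gamma x_i\le\ell_i(r)+1$, so
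$$-\gamma^2\ln H_i\le2\delta+C'_\delta\,e^{\ell_i(r)}.$$
All other factors are at least $e^{-o(\gamma^{-2})}$. Letting $r\to0$ and then $\delta\to0$ gives
\begin{equation}\label{den}
\liminf_{r\to0}\liminf_{\gamma\to0}\gamma^2\ln Z(1)\ge0 .
\end{equation}

\emph{Step 3: the numerator.} Let $F$ be the indicator of the event in \eqref{ld}, and take $r$ so small that $g$ is supported in $D$. There is $t'>0$, depending only on $t$ and $g$, such that for small $\gamma$
\begin{equation}\label{split}
F\le\mathbf 1_{|U|>t'}+\mathbf 1_{|f|>t'}+\mathbf 1_{\gamma|(\tilde X,g)|>t'} .
\end{equation}

We have $H_i\le1$ if $\chi_i<2$. For $\chi_i=2$, Lemma \ref{l3}(a) applies, because $\mu\nu'_i\ge\nu_i$ for small $\gamma$. Hence
$$\prod_iH_i\le(1+|U|)^{3n}e^{|f|}\,\Xi',$$
where $\Xi'$ does not depend on $U$ and $\|\Xi'\|_3\le C_r\gamma^{-4n}$. Put $\mathcal E=e^{|f|-\sigma f/\gamma}$. By H\"older's inequality, the expectation in \eqref{Z} is at most
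$$C_r\gamma^{-4n}(1+|U|)^{3n}\exp\Big(\frac{3\Var(\tilde X,\tau)}{2\gamma^2}\Big)\,\|F\mathcal E\|_3 .$$

For small $\gamma$ we have $\mathcal E\le e^{-A_0f/2\gamma^2}$ on $\{f\ge0\}$, and $\mathcal E\le e^{-2A_0f/\gamma^2}$ on $\{f<0\}$. By Lemma \ref{a3}, $\|\mathcal E\|_6\le e^{o(\gamma^{-2})}$. On $\{f<-t'\}$ we have $\mathcal E\le e^{-A_0t'/\gamma^2}e^{-3A_0f/\gamma^2}$, so the same lemma gives
$$\|\mathbf 1_{|f|>t'}\,\mathcal E\|_3\le e^{-(A_0t'/2-o(1))/\gamma^2}.$$
The last event in \eqref{split} has probability at most $2e^{-c_0/\gamma^2}$, with $c_0>0$ independent of $r$. By H\"older's inequality, its contribution to $\|F\mathcal E\|_3$ is at most $e^{-(c_0/6-o(1))/\gamma^2}$.

Finally, as $\gamma\to0$ and then $r\to0$, the function $\gamma\sigma U-A(e^U-1)$ tends to $A_0(U+1-e^U)$. This limit is nonpositive, and is bounded away from $0$ on $\{|U|>t'\}$. Laplace's method and \eqref{var} now show, for each of the three terms in \eqref{split}, and hence for $F$, that
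$$\limsup_{r\to0}\limsup_{\gamma\to0}\gamma^2\ln Z(F)<0 .$$
The ratio $Z(F)/Z(1)$ does not depend on $r$. Together with \eqref{den}, this proves \eqref{ld}.

\emph{Step 4: convergence in $H^{-1}$.} The bound \eqref{tight} passes to $\P^*_{\alpha,\z}$ for test functions of mean zero. Apply it to $\pm\gamma\ell e$. Since $\gamma(\sigma+\sum_i|\alpha_i|)$ is bounded, $\gamma\phi$ modulo constants is tight in $H^{-1}(\S^2)$. Now \eqref{ld} controls the constant and identifies the limit on a dense set of test functions.\qed

\appendix
\section{Auxiliary lemmas}

\begin{lemma}\label{a1}
Let $w_T(x)\ge0$ be random functions such that $e^{-bx}w_T(x)$ is nonincreasing, where $b\ge0$. Let $\xi$ be a Gaussian variable on the same space. No independence is assumed.

{\rm(a)} If $\|w_T(x)\|_{2p}\le Ae^{C|x|}$ for all $x$, then $\|w_T(\xi)\|_p\le C'A$, where $C'$ depends only on $C,b,p$ and the law of $\xi$.

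{\rm(b)} Suppose that $w_T(x)-h(x)K_T\to0$ in probability for each $x$, where $h$ is a.s. continuous and $(K_T)$ is tight. Then $w_T(\xi)-h(\xi)K_T\to0$ in probability.
\end{lemma}

\begin{proof}
If $j\delta\le\xi<(j+1)\delta$, then
$$e^{-b\delta}w_T((j+1)\delta)\le w_T(\xi)\le e^{b\delta}w_T(j\delta).$$
With $\delta=1$ this gives $\|w_T(\xi)\|_p\le e^b\sum_j\P(j\le\xi<j+1)^{1/2p}\|w_T(j)\|_{2p}$, which proves (a). For (b), restrict to $|\xi|\le N$, and let $T\to\infty$, then $\delta\to0$, then $N\to\infty$.
\end{proof}

In Section \ref{s:dec}, part (a) applies for every $p$ to both $w_T$ and $h$. The convergence in (b) then holds in every $L^p$.

\begin{lemma}\label{a2}
Let $U\in L^2(\P)$, and let $K^i_T=k_i(Y^i(T+\cdot,\cdot))$ with $K_0^i$ in every $L^p$. Then
$$\E\Big[U\prod_iK_T^i\Big]\to\E[U]\prod_i\E[K^i_0]\qquad(T\to\infty).$$
\end{lemma}

\begin{proof}
By stationarity, H\"older's inequality and density, we may assume that $U$ and the $k_i$ are polynomials in finitely many smooth, compactly supported linear functionals. Such a functional of $Y^i(T+\cdot,\cdot)$ is the integral of $X$ against a signed measure. This measure has total mass zero and bounded variation, and is supported within $O(e^{-T})$ of $z_i$. Its covariance with a fixed smooth functional of $X$ therefore tends to $0$. So does its covariance with the corresponding functionals at $z_j$, $j\ne i$. Wick's formula concludes.
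\end{proof}

The last lemma uses the argument of Paouris and Valettas \cite{PV} for lower tails of convex functions. See \cite{LX} for other applications of this argument to chaos.

\begin{lemma}\label{a3}
Let $\bar\rho$ be a probability measure with bounded density on $\S^2$, and let $f=\ln\int:\!e^{\gamma X}\!:d\bar\rho-\gamma(X,\bar\rho)$. As $\gamma\to0$, $f/\gamma\to0$ in probability, and $\E[e^{-\theta f/\gamma^2}]\le e^{o(\gamma^{-2})}$ for each $\theta>0$.
\end{lemma}

\begin{proof}
We have
$$\E\Big[\Big(\int:\!e^{\gamma X}\!:d\bar\rho-1-\gamma(X,\bar\rho)\Big)^2\Big]=\iint\big(e^{\gamma^2G}-1-\gamma^2G\big)\,d\bar\rho\,d\bar\rho=O(\gamma^4),$$
which gives the first claim.

Expand $X$ in a basis of smooth functions with independent standard Gaussian coefficients. Let $f_N$ be defined like $f$, using only the first $N$ terms. Then $f_N\to f$ a.s., and $f_N$ is a convex function of the coefficients. By Ehrhard's inequality \cite{Ehr}, the function $h(t)=\Phi^{-1}(\P(f_N\le t))$ is concave.

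Fix $\delta>0$. For small $\gamma$ and then large $N$, the first claim gives $h(\delta\gamma)\ge2$ and $h(-\delta\gamma)\le-2$. By concavity, $h(-s\delta\gamma)\le-2s$ for $s\ge1$. Thus $\P(f_N\le-s\delta\gamma)\le e^{-2s^2}$ for $s\ge1$. Integrating this tail and using Fatou's lemma, we get $\E[e^{-\theta f/\gamma^2}]\le Ce^{C\theta^2\delta^2/\gamma^2}$ with $C$ absolute. Since $\delta$ is arbitrary, the lemma follows.
\end{proof}

\end{document}
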